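\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\E}{{\mathcal E}}

\begin{document}
\title[Periodic diffeomorphisms of four-manifolds]{Periodic diffeomorphisms of four-manifolds with nonzero Seiberg-Witten invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed smooth $4$-manifold with $H_1=0$, $b_2^{+}>1$ and nonzero Seiberg-Witten invariant. Suppose $X$ is minimal in the sense of Seiberg-Witten theory, as it is when $X$ is spin or minimal symplectic. We prove that only finitely many primes occur as orders of diffeomorphisms of $X$, and we bound them explicitly in terms of $b_2$ and the Seiberg-Witten invariant. This answers a question of W. Chen for these manifolds, which include every homotopy $K3$ surface. The main tool is a quadratic relation among equivariant Seiberg-Witten invariants, obtained from $U(2)$ monopoles with two spinors.
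\end{abstract}
\maketitle

\section{Introduction}

A constant $C$ is called a {\it Hurwitz-type bound} for a closed smooth $4$-manifold $X$ if $X$ has no diffeomorphism of prime order $p>C$. A manifold with a smooth circle action has no such bound. In \cite{C1}, W. Chen asked whether circle actions are the only obstruction, and on which invariants the bound depends. He established bounds for holomorphic actions and, when the symplectic class is rational, for symplectic actions. Smoothness is essential, since every closed simply connected $4$-manifold has locally linear $\Z_p$-actions for all primes $p>3$ (Edmonds \cite{E}). For smooth actions which preserve no further structure, we know of no published bound for any simply connected $4$-manifold. See \cite{C3} for further discussion.

The Seiberg-Witten invariant obstructs circle actions. If it is nonzero and $b_2^{+}>1$, a circle action has no fixed points (Baldridge \cite{Bald}), and its orbits have infinite order in $\pi_1$ (Chen \cite{C2}). On the other hand, Corollary 1.6 of \cite{C2} gives manifolds with $b_1=3$ and no circle actions, all with the same homology and Seiberg-Witten invariant, which have periodic diffeomorphisms of unbounded orders. So these two invariants cannot provide a bound in general. In this paper we show that they do provide one for minimal manifolds with $H_1=0$.

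Throughout, $X$ is a closed, connected, oriented, smooth $4$-manifold with $H_1(X;\Z)=0$ and $b_2^{+}>1$. Its Euler number and signature are $\chi$ and $\sigma$. A {\it basic class} is the first Chern class of a $Spin^c$-structure with nonzero Seiberg-Witten invariant.

\subsection{A Hurwitz-type bound for smooth actions}

We say that $X$ is {\it SW-minimal} if no two basic classes satisfy $(c-c')^2=-4$. This is the usual numerical condition which prevents $X$ from being a blow-up. Let $\delta(X)$ be the greatest common divisor of the values of $SW_X$. Let $\ell(X)$ be the largest divisibility of a class $\frac12(c-c')$, where $c\neq c'$ are basic classes with $(c-c')^2=0$. If there is no such pair, put $\ell(X)=1$.

\begin{theorem}
Suppose $X$ has nonzero Seiberg-Witten invariant and is SW-minimal. If $X$ has a diffeomorphism of prime order $p$, then either $p$ divides $\delta(X)$, or
$$
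p\leq (12\chi\ell)^{7\chi\ell}, \qquad \ell=\ell(X).
$$
In particular, $X$ has a Hurwitz-type bound.
\end{theorem}

\begin{corollary}
Let $X$ have $H_1(X;\Z)=0$ and $b_2^{+}>1$.
\begin{itemize}
\item[(1)] If $X$ is spin and has nonzero Seiberg-Witten invariant, then $X$ has a Hurwitz-type bound. This applies to every smooth manifold homeomorphic to the $K3$ surface.
\item[(2)] If $X$ is a minimal symplectic $4$-manifold, then $X$ has a Hurwitz-type bound.
\item[(3)] If $X$ is a minimal surface of general type, then every diffeomorphism of $X$ of prime order has order at most $(12\chi)^{7\chi}$.
\end{itemize}
\end{corollary}

\noindent{\bf Remarks:}\hspace{1mm}
(1) For the manifolds considered, Theorem 1.1 answers the Main Question and Question 1.5(3) of \cite{C1}. In Corollary 1.2 the diffeomorphism need not preserve a symplectic or a complex structure, and its fixed set may contain surfaces.

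(2) A term such as $\ell(X)$ is to be expected. In Example 1.3 of \cite{C1}, where $b_2^{+}=1$, the order of the action grows with the divisibility of a canonical class of square zero.

(3) We have not tried to optimize the bound. The theorem does not cover blow-ups or the case $b_2^{+}=1$, and it does not bound orders which are powers of a small prime.

\subsection{Quadratic relations}

Chen's proof in the symplectic case studies an invariant pseudoholomorphic canonical curve near the fixed points. A smooth action comes with no such curve, and with no invariant almost complex structure. Moreover, the equivariant Seiberg-Witten equations treat one $Spin^c$-structure at a time, whereas $\ell(X)$ compares two.

We therefore use a $U(2)$ gauge theory with two spinors. It has a circle symmetry whose fixed points are {\it pairs} of Seiberg-Witten monopoles, and localization yields a quadratic relation (Theorem 2.1). From this relation we recover enough of the missing geometry. An extremal basic class is the canonical class of a complex structure near the fixed set (Lemma 3.3). The difference of two suitable basic classes behaves like an invariant connected curve: there is a representation which plays the role of its space of holomorphic $1$-forms (Lemma 3.4). For large $p$ these facts contradict the fixed point formula.

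The use of a circle action on nonabelian monopoles goes back to Pidstrigach and Tyurin \cite{PT} and was developed by Feehan and Leness \cite{FL}. In \cite{FKLM} it was used to derive linear relations among Seiberg-Witten invariants, assuming that reducibles with zero invariant contribute nothing. We prove the corresponding statement in our setting by a homological argument, without gluing theory. Our moduli space is an analogue of a Quot scheme, for which localization to products is familiar (cf. \cite{OP}); localization for several abelian spinors appears in \cite{DGP}. Equations with several spinors are in general noncompact (cf. \cite{HW}). We isolate a compact part by means of a large perturbation of the kind introduced by Taubes \cite{T1}.

\section{A quadratic relation for equivariant Seiberg-Witten invariants}

In this section $b_2^{+}$ is odd, as it must be if $SW_X\neq0$, and $\chi_h=(1+b_2^{+})/2$. We treat two situations together. Either $G=\Z_p$, with $p$ odd, acts smoothly on $X$ and trivially on $H^\ast(X)$; then $\F=\F_p$ and $H^{even}(BG;\F)=\F[u]$. Or $G$ is trivial, $\F=\Q$ and $u=0$.

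Line bundles and $Spin^c$-structures on $X$ have equivariant lifts, unique up to a character. We write tensor products additively. For an equivariant $Spin^c$-structure $\s$ with first Chern class $c$, put $n(\s)=(c^2-2\chi-3\sigma)/8$. Then
\begin{equation}\label{add}
n(\s+L_1+L_2)+n(\s)=n(\s+L_1)+n(\s+L_2)+L_1\cdot L_2 .
\end{equation}
Let $I(\s)\in R(G)$ be the index of the Dirac operator; it has dimension $\chi_h+n(\s)$. Let $J(L)\in R(G)$ be minus the index of $d^\ast+d^{+}$ coupled to $L$. This is the index of the Dirac operator twisted by $S^{+}\otimes L$, and it has dimension $L^2+2\chi_h$. For $R=\sum m_jq^j\in R(G)$, where $q$ is a generating character, put
$$
e(R;x)=\prod_j(x+ju)^{m_j}.
$$

We use the following properties of the equivariant Seiberg-Witten invariant, all from Baraglia \cite{Bar}.
\begin{itemize}
\item[(a)] It is an $\F[u]$-linear map $\varphi_\s:\F[u,x]\rightarrow\F[u]$ of degree $-2n(\s)$, where $\deg u=\deg x=2$. It is nonzero for only finitely many $\s$, is compatible with charge conjugation, and reduces to the ordinary invariant at $u=0$. Modulo $u^{m+1}$ it is given by integration over the fiber in the moduli space of the family $X\times_G S^{2m+1}\rightarrow B=S^{2m+1}/G$. (For trivial $G$ we take $B$ to be a point.)
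\item[(b)] (Localization) There are $w_j\in\F$ such that $\varphi_\s(f)$ is the sum over $j$ of $w_j$ times the coefficient of $(x+ju)^{-\chi_h}$ in the Laurent expansion of $f/e(I(\s);x)$ at $x=-ju$.
\item[(c)] (Blow-up) Let $\s'$ extend $\s$ over the equivariant blow-up of $X$ at a fixed point. Then $\varphi_{\s'}(f)=\pm\varphi_\s(e(R;x)f)$, where $R$ is the representation $I(\s)-I(\s')$.
\end{itemize}
The points $-ju$ whose term in (b) is not identically zero form the {\it support} of $\varphi_\s$. We call $\s$ {\it $G$-basic} if $0$ is in the support. Twisting by a character translates the support, so its points correspond to the $G$-basic lifts. If $\s$ is $G$-basic, the trivial character has multiplicity $\chi_h+\nu$ in $I(\s)$ for some $\nu\geq0$, and the term $j=0$ sends $x^\nu f$ to a nonzero multiple of $f(0)$.

Now fix equivariant $Spin^c$-structures $W_1,W_2,W_3$, an equivariant line bundle $\Lambda$, and $\theta\in\F[u,x]$. A {\it splitting} is an ordered pair $\mathbf L=(L_1,L_2)$ of classes in $H^2(X)$ with sum $\Lambda$. We choose lifts so that $L_1+L_2=\Lambda$ equivariantly. For $f\in\F[u,x_1,x_2]$ put
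$$
\langle f\rangle_{\mathbf L}=(\varphi_{W_1+L_1}\otimes\varphi_{W_2+L_2})\bigl(\theta(x_1+x_2)f\bigr).
$$
With a further variable $t$ of degree $2$, put $y_1=x_1+t$, $y_2=x_2$, and
$$
\Omega_{\mathbf L}=\frac{e(J(L_1-L_2);\,y_1-y_2)}{e(I(W_2+L_1);\,y_1)\;e(I(W_1+L_2);\,y_2-t)},
$$
expanded in descending powers of $t$. Finally, let $s_j$ be the part of degree $2j$ of
$$
e(I(W_3+L_1);1+y_1)^{-1}\,e(I(W_3+L_2);1+y_2)^{-1}.
$$

\begin{theorem}
Let $m\geq 0$, and suppose that $\langle\;\cdot\;\rangle_{\mathbf L}$ vanishes identically modulo $u^{m+1}$ for every splitting with $L_1\cdot L_2<0$. Then for every $j\geq0$ the sum
$$
\sum_{L_1\cdot L_2=0}\pm\,\langle s_j\,\Omega_{\mathbf L}\rangle_{\mathbf L}
$$
contains no negative powers of $t$, modulo $u^{m+1}$. The signs do not depend on $m,j,\theta$ or $W_3$.
\end{theorem}

If the hypothesis holds for all $m$, the sum is a polynomial in $t$. By homogeneity we may then set $u=1$ when $G=\Z_p$, and by (b) each summand becomes a rational function of $t$.

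\vspace{2mm}

The rest of this section proves Theorem 2.1. Fix an invariant metric, invariant connections on the $W_f$ and on $\Lambda$, and a nonzero self-dual harmonic form $\omega$, which is automatically invariant. A {\it configuration of level $i\geq0$} consists of a Hermitian rank $2$ bundle $E$ with $c_1(E)=\Lambda$ and $c_2(E)=-i$, a unitary connection $A$, and spinors $\Psi_f\in\Gamma(W_f^{+}\otimes E)$ for $f=1,2$. We take $A$ and $\Psi$ of class $L^8_1$. Define $\mu(\Psi)\in\Lambda^{+}\otimes\mathfrak u(E)$ by $\langle\mu(\Psi),\xi\rangle=\sum_f\langle\xi\cdot\Psi_f,\Psi_f\rangle$, using Clifford multiplication. The equations are
\begin{equation}\label{mon}
D_A\Psi_1=0,\qquad D_A\Psi_2=0,\qquad F_A^{+}=\mu(\Psi)-\sqrt{-1}\,r\,\omega\otimes 1_E .
\end{equation}
Their index modulo gauge drops by $4$ with each level: the curvature equation loses $8$, and each Dirac equation gains $2$.

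Let $E_f$ be the smallest parallel subbundle of $E$ in which $\Psi_f$ takes values. A configuration is {\it nondegenerate} if $E_1,E_2\neq0$ and $E_1+E_2=E$. It then has trivial stabilizer in the gauge group. It is {\it split} if in addition $E_1\perp E_2$. In that case $E=L_1\oplus L_2$ with $L_f=E_f$, the level is $-L_1\cdot L_2$, and \eqref{mon} decouples into perturbed Seiberg-Witten equations for $W_1+L_1$ and $W_2+L_2$. The circle $T$ acts by scalar multiplication on $\Psi_1$. On gauge classes of nondegenerate configurations it fixes the split ones and acts freely on the others.

\begin{lemma}
There is a constant $M$ such that the following holds for all large $r$. Every solution of \eqref{mon} with $\|\Psi\|_{L^2}^2\leq(M+1)r$ is nondegenerate and has $\|\Psi\|^2_{L^2}<Mr$. The direct sum of any two solutions of the abelian equations is such a solution. For fixed $r$, the spinors of these solutions are uniformly bounded in $L^\infty$.
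\end{lemma}

\begin{proof}
We begin with a pointwise statement. There are constants $\epsilon,c_0>0$ such that, at a point where $\omega\neq0$,
\begin{equation}\label{pt}
|\mu(\psi)-\sqrt{-1}\,\omega\otimes 1_E|\leq\epsilon|\omega|
\end{equation}
implies that $|\psi|^2\leq c_0|\omega|$, that $\psi_1,\psi_2\neq 0$, and that $\psi$ spans $E$. Indeed, decompose $W_f^{+}$ into eigenlines of $\omega$. Then $\psi$ becomes a pair $(\alpha,\beta)$ of $2\times2$ matrices with columns indexed by $f$. After rescaling, \eqref{pt} with small $\epsilon$ gives
$$
\|\alpha\alpha^\ast-\beta\beta^\ast-1\|\leq\tfrac12,\qquad\|\alpha\beta^\ast\|\leq\tfrac12 .
$$
Hence $\alpha$ is invertible with $\|\alpha^{-1}\|\leq\sqrt2$. It follows that $\|\beta\|\leq1$, and then that $\|\alpha\|\leq2$.

The maximum principle bounds $|\Psi_f|^2/r$ for abelian solutions, uniformly in $r\geq1$ and in the line bundle. Choose $M>c_0\int|\omega|$ large enough to cover their direct sums.

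The integral of $\mathrm{tr}\,F_A\wedge\omega$ depends only on $\Lambda$. So the integrated Weitzenb\"ock formula gives
$$
\|\nabla_A\Psi\|_{L^2}^2+\|F_A^{+}\|_{L^2}^2\leq C(r+\|\Psi\|_{L^2}^2),
$$
with $C$ independent of $r$ and of the level. Put $\psi=\Psi/\sqrt r$, and suppose $\|\psi\|^2_{L^2}\leq M+1$. By the Kato and Sobolev inequalities $\psi$ is bounded in $L^4$, independently of $r$. Also $\|\mu(\psi)-\sqrt{-1}\,\omega\otimes 1_E\|_{L^2}^2=O(1/r)$. The zero set of $\omega$ has measure zero. Hence \eqref{pt} holds, with $\omega\neq0$, outside a set whose measure tends to $0$ as $r\rightarrow\infty$. This gives nondegeneracy, and together with the $L^4$ bound it gives $\|\psi\|^2_{L^2}\leq c_0\int|\omega|+o(1)<M$.

Finally, the pointwise Weitzenb\"ock formula gives $d^\ast d|\Psi|^2\leq C_r|\Psi|^2$, so the $L^2$ bound implies an $L^\infty$ bound.
\end{proof}

We fix such an $r$. Next we construct perturbations which are insensitive to bubbling. Let $Q_A=(\nabla_A^\ast\nabla_A+1)^{-1}$, acting on sections of $E$. Let $\mathcal S_f$ be the collection of expressions
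$$
\tau=Q_Ah_1Q_Ah_2\cdots Q_A(\vartheta\,\Psi_f),\qquad h_i\in C^\infty(X),\quad\vartheta\in C^\infty((W_f^{+})^\ast).
$$
Each is a smooth, gauge equivariant map from configurations to $L^8_2(E)$. Kato's inequality gives $|Q_Av|\leq(d^\ast d+1)^{-1}|v|$. Hence $\|\tau\|_{L^\infty}+\|\nabla_A\tau\|_{L^2}\leq C_\tau\|\Psi\|_{L^8}$, with $C_\tau$ independent of $A$ and $E$.

\begin{lemma}
For every configuration, the sections $\tau\in\mathcal S_f$ span $E_f$ at every point of $X$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the $L^2$-closure of the $C^\infty(X)$-module which they generate. It commutes with multiplication by functions, so it is a bundle endomorphism. It commutes with $Q_A$, hence with $\nabla_A^\ast\nabla_A$ and with the commutators of this operator with functions. These commutators give all covariant derivatives, so $\Pi$ is parallel. Since $Q_A$ is injective, $\Pi$ fixes the components of $\Psi_f$. Thus its image is $L^2(E_f)$. Finally, $Q_A^2$ maps $L^2(E_f)$ continuously onto a dense subspace of $C^0(E_f)$, so the span of $\mathcal S_f$ is dense in $C^0(E_f)$.
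\end{proof}

In particular, a nondegenerate configuration is split if and only if all the functions
$$
z=\int_X\langle\tau,\tau'\rangle,\qquad\tau\in\mathcal S_1,\ \tau'\in\mathcal S_2,
$$
vanish on it. These functions have $T$-weight one.

From now on we work in the family over $B$, and we allow a parameter $o$ in a bounded ball of a finite dimensional $T$-representation $O$. A {\it model term} is a $T$-equivariant term $\eta\otimes\tau$ added to a Dirac equation, or the skew-Hermitian part of a $T$-equivariant term $\xi\otimes\tau\tau'^\ast$ added to the curvature equation. Here $\tau,\tau'\in\mathcal S_1\cup\mathcal S_2$. The coefficients $\eta\in C^0(W_f^{-})$ and $\xi\in C^0(\Lambda^{+}\otimes\C)$ are smooth, compactly supported functions of $o$, of finitely many $z$, and of a point in a trivializing chart of $B$.

A {\it perturbation} is a countable sum of model terms whose coefficients decay so fast that the sum converges with all derivatives, and also converges in the norm $\sup\|\cdot\|_{L^\infty}/(1+\|\Psi\|^2_{L^8})$. As usual, any countable set of model terms generates a separable Banach space of perturbations, to which the Sard-Smale theorem applies. A perturbation is defined on all levels at once, and its derivative is a compact operator.

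We compare configurations of different levels as follows. Since $b_1=0$, the unitary isomorphisms $\det E\cong\Lambda$ which put $\det A$ in Coulomb gauge form a circle. For two configurations equipped with such isomorphisms, define their distance to be
$$
\inf_g\ \Bigl(\|\nabla_{A,A'}\,g\|_{L^2}+\|1-\det g\|_{L^1}+\|g\Psi-\Psi'\|_{L^8}+\|g^\ast\Psi'-\Psi\|_{L^8}\Bigr),
$$
where $g\in L^2_1(\mathrm{Hom}(E,E'))$ has pointwise operator norm at most $1$. Composition gives the triangle inequality. If the distance is zero, a weak limit of such maps $g$ is a gauge equivalence. So we obtain a metric on gauge classes, and we divide by the isometric action of the circle to forget the isomorphism. We call the resulting topology {\it weak}. The $L^2$ and $L^8$ norms of $\Psi$ are weakly continuous. Unlike the Uhlenbeck topology, the weak topology does not record the positions of bubbles.

\begin{lemma}
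Consider a sequence of solutions, for a convergent sequence of perturbations and parameters, with $\|\Psi\|_{L^8}$ bounded. Then the levels are bounded, and a subsequence of constant level $i$ converges weakly to a solution of level $i'\geq i$. Along it the functions $z$ converge, and if the limit is nondegenerate, so are almost all terms. If $i'=i$, the convergence is in $L^8_1$ modulo gauge.
\end{lemma}

\begin{proof}
Put $w^2=1+|\Psi|^2$. Then $|D_A\Psi|\leq C$ and $|F_A^{+}|\leq Cw^2$. Pairing the Weitzenb\"ock formula with $w^{2k-2}\Psi$, and using the Kato, Sobolev and H\"older inequalities, we get
$$
\|w^k\|^2_{L^4}\leq Ck^4\,\|w^2\|_{L^4}\,\|w^k\|^2_{L^{8/3}},\qquad k\geq1 .
$$
Iteration bounds $\Psi$, and hence $F_A^{+}$, in $L^\infty$. By the Chern-Weil formula the level and $\|F_A\|_{L^2}$ are bounded.

Uhlenbeck's theorems now apply (\cite[\S4.4]{DK}, \cite{U}; see \cite[\S3]{K} for connections with bounded $F^{+}$). After passing to a subsequence and applying bundle isomorphisms $g_n$ outside a finite set, the connections and spinors converge there, weakly in $L^8_{1,loc}$ and locally uniformly. The limit connection extends to an $L^8_1$ connection on a bundle over $X$. The determinant connections are bounded in $L^8_1$, so we may assume $\det g_n\rightarrow 1$. Since $F^{+}$ does not concentrate, the energy lost at the finite set is $8\pi^2(i'-i)$. Thus $i'\geq i$, and the finite set may be taken empty if $i'=i$.

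Each $\tau\in\mathcal S_f$ converges, boundedly and locally uniformly off the finite set, to the corresponding section of the limit. To see this, use induction on the length of $\tau$. If $v_n$ is bounded and converges to $v$ in this sense, then by interior estimates $Q_{A_n}v_n$ subconverges to a bounded $L^2_1$ solution of $(\nabla_A^\ast\nabla_A+1)\tau=v$ off the finite set. Points have zero capacity, so this solution is $Q_Av$.

The assertions about $z$ and nondegeneracy follow, using Lemma 2.3. The limit solves the perturbed equations off the finite set. Since it is bounded, it solves them on $X$ and is of class $L^8_1$. Multiplying $g_n$ by cutoff functions whose gradients are small in $L^2$ shows that the convergence is weak convergence as defined above. The last assertion follows from the elliptic estimate.
\end{proof}

\noindent{\bf Proof of Theorem 2.1}

\vspace{1mm}

All homology has coefficients in $\F$. Let $\mathcal U$ be the set of nondegenerate configurations with $\|\Psi\|_{L^2}^2<(M+1)r$ and $\|\Psi\|_{L^8}<M'$, where $M'$ exceeds the bound for the solutions in Lemma 2.2. By Lemmas 2.2 and 2.4, for every sufficiently small perturbation the solutions in $\mathcal U$ form a weakly compact set.

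\vspace{1mm}

{\bf Step 1}: {\it The split solutions.} Let $\mathcal B_{\mathbf L}$ be the space of split configurations of type $\mathbf L$ in the family, modulo gauge. Its cohomology is $H^\ast(B)[x_1,x_2]$. By Lemma 2.3 we can choose a small finite sum $\mathfrak p_0$ of model terms, with smooth coefficients and no parameter $o$, for which the split solutions in $\mathcal U$ are regular as solutions of the abelian equations. They form a compact manifold $Z=\bigsqcup Z_{\mathbf L}$. A homotopy of small perturbations joins $\mathfrak p_0$ to the usual perturbations of the two Seiberg-Witten equations. Hence integration over the fiber of $Z_{\mathbf L}\rightarrow B$ is $\pm\varphi_{W_1+L_1}\otimes\varphi_{W_2+L_2}$ modulo $u^{m+1}$. The hypothesis therefore says that
\begin{equation}\label{null}
\theta(x_1+x_2)\cap[Z_{\mathbf L}]=0\ \text{ in }H_\ast(\mathcal B_{\mathbf L})\qquad\text{if }L_1\cdot L_2<0 .
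\end{equation}

\vspace{1mm}

{\bf Step 2}: {\it Adding parameters.} We now arrange that \eqref{null} holds inside a space of solutions. Put $\mathcal B=\bigsqcup\mathcal B_{\mathbf L}$. The kernel of $H_\ast(Z)\rightarrow H_\ast(\mathcal B)$ is finite dimensional. So there are a compact manifold with boundary $P\subset\R^N$ containing $Z$, and a smooth map $\gamma:P\rightarrow\mathcal B$ extending the inclusion, such that this kernel dies in $H_\ast(P)$. We may assume that $\gamma$ takes values in smooth configurations.

For $y\in P$, let $\zeta(y)$ be the error by which $\gamma(y)$ fails to solve the equations perturbed by $\mathfrak p_0$. By Lemma 2.3 and a partition of unity, there is a finite sum $\mathfrak q_y$ of model terms, depending smoothly on $y\in\R^N$, whose value at $\gamma(y)$ is $\zeta(y)$ when $y\in P$. Use the perturbation $\mathfrak p_0+s\mathfrak q_y$, with parameters $(y,s)\in\R^{N+1}$. Then $y\mapsto(\gamma(y),y,1)$ maps $P$ into the split solutions. Since $\zeta$ vanishes on $Z$, the restriction of this map to $Z$ is homotopic through split solutions to the inclusion at the parameter $0$: first shrink $s$ to $0$, and then $y$. Let $\Gamma$ be the union of the images of $P$ and of this homotopy.

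The set $\Gamma$ is compact. By Lemma 2.3 we can add finitely many model terms, linear in new parameters $o'\in\R^{N'}$ of weight zero and $o''\in\C^{N''}$ of weight one, so that the full linearization, including the parameters, is surjective along $\Gamma$. Put $O=\R^{N+1+N'}\oplus\C^{N''}$. Let $\tilde Z=\bigsqcup\tilde Z_{\mathbf L}$ be a relatively compact open neighborhood of $\Gamma$ in the manifold of $T$-fixed solutions with surjective linearization. Then \eqref{null} holds in $H_\ast(\tilde Z_{\mathbf L})$. By adding further copies of $\C$ to $O$, we may assume that the expected dimension $d$ of the parametrized moduli space of level $0$ satisfies
\begin{equation}\label{big}
d-2j\geq\dim\tilde Z+2 .
\end{equation}

At a point which is not $T$-fixed, some $z$ or some coordinate of $o''$ is nonzero. Using this function and its conjugate to adjust weights, we see from Lemma 2.3 that the model terms which vanish on the fixed locus span a dense subspace of the target at that point. Add a small generic sum of such terms. Then all non-fixed solutions in $\mathcal U$ are regular, on all levels, and the points of $\tilde Z$ remain regular solutions.

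Let $Y$ be the space of all solutions in $\mathcal U$, with the weak topology, from which the fixed points outside $\tilde Z$ are deleted. By Lemma 2.4 it is locally compact and has finitely many levels $Y_i$, and each $\bigcup_{i'\geq i}Y_{i'}$ is closed. Moreover:
\begin{itemize}
\item $Y^T=\tilde Z$, and $T$ acts freely on its complement;
\item $Y_0$ is a manifold of dimension $d$, and $Y_i\setminus\tilde Z$ is a manifold of dimension $d-4i$;
\item the subset $Y(0)$ where $o=0$ is compact, and $Y(0)\cap\tilde Z=Z$.
\end{itemize}
The determinant line of the $U(2)$ deformation complex is orientable by \cite{D}, the Dirac operators are complex, and $G$ has odd order. We fix an orientation of this line, and so orient $Y_0$. The circle of Coulomb gauges for $\det A$ defines a class in $H^2_T(Y)$.

Over $\tilde Z_{\mathbf L}$ the universal bundle is the sum of $L_1$ and $L_2$, twisted by line bundles with equivariant Chern classes $y_1=x_1+t$ and $y_2=x_2$; this fixes the sign of $t\in H^2(BT)$. So the class just defined restricts to $\pm(y_1+y_2)$. In particular $\theta(x_1+x_2)$ extends to a class $\theta\in H_T^\ast(Y)$.

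\vspace{1mm}

{\bf Step 3}: {\it A homology class.} We use equivariant Borel-Moore homology, $H_k^T(Y)=H^{BM}_{k+2n}(Y\times_TS^{2n+1})$ for large $n$. It vanishes above the dimension, and it has long exact sequences for closed invariant subsets. The Dirac operators on $W_3\otimes E$ have an equivariant index bundle over $Y_0$. Its $j$-th Segre class restricts to $s_j$ on the fixed locus, and we denote it by $s_j$ as well. We claim that $s_j\cap[Y_0]$ is the restriction of a class $\Xi\in H^T_{d-2j}(Y)$.

Put $Y^\circ=(Y\setminus\tilde Z)/T$. Choose $a\geq 0$ such that the complex index of these operators on level $0$, plus $a$, is a positive number $\rho$. Let $\mathcal N\rightarrow Y^\circ$ be the space of pairs $(\Phi,v)\in\Gamma(W_3^{+}\otimes E)\times\C^a$, modulo unit scalars, with
$$
\|\Phi\|_{L^2}^2+|v|^2=1,\qquad D_A\Phi=\mathfrak r(\Phi,v).
$$
Here $\mathfrak r$ is a generic, rapidly convergent sum of $T$-equivariant terms $\lambda(\Phi,v)\,\eta\otimes\tau$, with $\eta$ as in a model term. The functional $\lambda$ is either a coordinate of $v$, or $\int\langle\Phi,\vartheta\otimes\tau'\rangle$ with $\vartheta\in C^\infty(W_3^{+})$. By Lemma 2.3 these terms achieve transversality on every level.

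The map $\mathcal N\rightarrow Y^\circ$ is proper: $D_A\Phi$ and $F_A^{+}$ are bounded, so the definition of the weak topology and the proof of Lemma 2.4 apply with $\Phi$ included. The complex index of the third operator rises by one with each level. Hence the dimension of $\mathcal N$ drops by $4-2=2$ with each level, and $\mathcal N$ has a Borel-Moore fundamental class. Cap it with $c_1(\mathcal O(1))^{\rho-1+j}$ and push it forward to $Y^\circ$. On level $0$ the result is Poincar\'e dual to $s_j$, by the standard formula for Segre classes. We obtain a class in $H^T_{d-2j}(Y\setminus\tilde Z)$. By \eqref{big} it extends to $Y$, and the extension restricts to $s_j\cap[Y_0]$. This proves the claim.

\vspace{1mm}

{\bf Step 4}: {\it Localization.} Cap $\Xi$ with $\theta$ and with the Thom class of $O$. The result lies in $H_\ast^T(Y(0))$. Since $Y(0)$ is compact, it pushes forward to an element of $H_\ast^T(B)=H^\ast(B)[t]$. We compute this element after inverting $t$.

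Since $T$ acts freely off $\tilde Z$, the class $\Xi$ then comes from $\tilde Z$. By Poincar\'e duality it is the image of $\sum\alpha_{\mathbf L}\cap[\tilde Z_{\mathbf L}]$, for some classes $\alpha_{\mathbf L}\in H^\ast(\tilde Z_{\mathbf L})[t^{\pm1}]$. The equation $o=0$ cuts out $Z$ transversally in $\tilde Z$. So our element is the image in $B$ of
$$
\sum_{\mathbf L}\pm\, t^{N''}\alpha_{\mathbf L}\cap\bigl(\theta\cap[Z_{\mathbf L}]\bigr).
$$
If $L_1\cdot L_2<0$, then $\theta\cap[Z_{\mathbf L}]=0$ in $H_\ast(\tilde Z_{\mathbf L})$, and the term vanishes whatever $\alpha_{\mathbf L}$ may be. If $L_1\cdot L_2=0$, then $Y$ is a manifold near $\tilde Z_{\mathbf L}$, and $\alpha_{\mathbf L}$ is $s_j$ divided by the Euler class of the normal bundle. In $K$-theory this bundle is $\C^{N''}$ plus the index of the off-diagonal part of the linearization. The component of $\Psi_2$ in $L_1$ contributes $I(W_2+L_1)$ with weight $y_1$. The component of $\Psi_1$ in $L_2$ contributes $I(W_1+L_2)$ with weight $y_2-t$. The connection contributes $-J(L_1-L_2)$ with weight $y_1-y_2$. So the term is $\pm\langle s_j\Omega_{\mathbf L}\rangle_{\mathbf L}$. Up to an overall sign, its sign comes from comparing orientations of determinant lines on a single fiber $X$. This proves Theorem 2.1.

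\section{Constraints on basic classes and fixed points}

In this section $X$ satisfies the hypotheses of Theorem 1.1, and $G$ is as in Section 2. If $G=\Z_p$, we assume that the action is nontrivial, that $p>5\chi$, and that $p\nmid\delta(X)$. Let $\B\subset H^2(X)$ be the finite set of first Chern classes of those $\s$ with $\varphi_\s\neq0$ and $n(\s)=0$. It is symmetric under $c\mapsto-c$.

\begin{lemma}
The set $\B$ is nonempty, and $\varphi_\s=0$ whenever $n(\s)>0$. Every vertex $c$ of the convex hull of $\B$ is a basic class of $X$, and it has exactly one $G$-basic lift $\s$. This lift satisfies
$$
\varphi_\s(f)=SW_X(c)f(0),\qquad I(\s)+\overline{I(\s)}=2\chi_h .
$$
\end{lemma}

\begin{proof}
Let $n_0$ be the maximum of $n(\s)$ over all $\s$ with $\varphi_\s\neq0$. Since $SW_X$ is nonzero in $\F$, we have $n_0\geq0$. Let $c$ be a vertex of the convex hull of the classes which attain $n_0$, and let $\s$ be a $G$-basic lift. Apply Theorem 2.1 with $W_1=W_2=\s$ and $\Lambda=0$. Suppose that a splitting has $L_1\cdot L_2\leq0$ and that both of its invariants are nonzero. By \eqref{add} both classes attain $n_0$, so $L_1=L_2=0$. Hence the hypothesis holds for all $m$, and there is only one term.

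Choose $W_3$ with index of dimension $1$, that is, with $c_1(W_3)^2=\sigma+8$. This is possible because the intersection form is either diagonal with a positive entry, or even with a hyperbolic summand. Then $s_{2j}$ is a symmetric polynomial in $y_1,y_2$, congruent to $(-y_1y_2)^j$ modulo $u$ and $y_1+y_2$. Take linear combinations of the relations, set $u=1$ if $G=\Z_p$, and write $\mathsf P(x)=e(I(\s);x)$. We find that
\begin{equation}\label{vert}
(\varphi_\s\otimes\varphi_\s)\left(g\cdot\frac{(t+x_1-x_2)^{2\chi_h}}{\mathsf P(x_1+t)\,\mathsf P(x_2-t)}\right)\in\F[t]
\end{equation}
for every polynomial $g$ in $t$, $x_1+x_2$ and $y_1y_2=(x_1+t)x_2$.

We examine \eqref{vert} at $t=0$. There these polynomials separate unordered pairs of points of the support. So for each such pair they contain, to any given order in $t$, the idempotent which selects that pair.

For the pair $\{0,0\}$, multiply the idempotent by $(y_1y_2)^\nu(x_1+x_2)^\nu$, where $\chi_h+\nu$ is the order of $\mathsf P$ at $0$. This has the effect of evaluating at $x_1=x_2=0$, and \eqref{vert} has order exactly $\nu+2\chi_h-2(\chi_h+\nu)=-\nu$ at $t=0$. Hence $\nu=0$. The same holds for every $G$-basic lift of $c$, so $\varphi_\s$ is a combination of point evaluations.

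Suppose $x_0\neq0$ is also in the support. Multiply the idempotent of $\{0,x_0\}$ by $y_1y_2$. This kills the term $(x_1,x_2)=(x_0,0)$, while the term $(0,x_0)$ has order $1-2\chi_h<0$, a contradiction. Hence $\varphi_\s$ is a nonzero multiple of evaluation at $0$.

Finally, $g=1$ shows that $t^{2\chi_h}/(\mathsf P(t)\mathsf P(-t))$ is a polynomial. Its degree is $-2n_0$. So $n_0=0$ and the polynomial is constant, which means that $I(\s)+\overline{I(\s)}=2\chi_h$. Also $\varphi_\s(1)=SW_X(c)$ by (a).
\end{proof}

From now on a {\it vertex} means the $G$-basic lift of a vertex of the convex hull of $\B$. For trivial $G$, Lemma 3.1 shows that all basic classes have square $2\chi+3\sigma$, so we do not need to assume simple type.

\begin{lemma}
All $c,c'\in\B$ satisfy $(c-c')^2\geq0$, or equivalently $c\cdot c'\leq2\chi+3\sigma$.
\end{lemma}

\begin{proof}
The second inequality passes to convex hulls. By Lemma 3.1 it therefore suffices to treat ordinary basic classes, and we take $G$ trivial. Let $-4\rho$ be the minimum of $(c-c')^2$, and suppose $\rho>0$. By SW-minimality, $\rho\geq2$. Among the pairs attaining the minimum, choose one for which $S=c+c'$ is a vertex of the convex hull of all their sums.

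Let $W_1=W_2$ have first Chern class $c'$, and put $\Lambda=\frac12(c-c')$, $W_3=W_1+\Lambda$ and $\theta=1$. Consider a splitting for which both $c_f=c'+2L_f$ are basic. Then $L_1\cdot L_2=0$ by \eqref{add}, so Theorem 2.1 applies. We have $L_1^2+L_2^2=-\rho$ and $L_f^2\geq-\rho$. Thus $-\rho\leq L_1^2\leq0$, and $L_1^2\neq-1$ by SW-minimality. If $L_1^2=-\rho$, then the pairs $(c_1,c')$ and $(c,c_2)$ attain the minimum and have sums $S\mp2L_2$. So $L_2=0$ in this case.

At $x_1=x_2=0$ we have $\Omega_{\mathbf L}=\pm t^{-\rho}$ and $s_j=\binom{-\chi_h-L_1^2}{j}t^j$. Theorem 2.1 therefore gives
$$
\sum_{\mathbf L}\pm\, SW_X(c_1)\,SW_X(c_2)\,f(L_1^2)=0
$$
for every polynomial $f$ of degree less than $\rho$. Let $f$ have as its roots the $\rho-1$ integers $k\neq-1$ with $-\rho<k\leq0$. Only the splitting $(\Lambda,0)$ survives, a contradiction.
\end{proof}

Now let $G=\Z_p$. The fixed set has Euler number $\chi$ by the Lefschetz formula, and total mod $p$ Betti number at most $\chi$ by Smith theory. So it is nonempty, and it consists of at most $\chi$ components, each a point or a $2$-sphere. Give a tubular neighborhood of each component an invariant complex structure compatible with the orientation.

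\begin{lemma}
Let $\s$ be a vertex. Near each fixed component $F$, it is equivariantly isomorphic to the canonical $Spin^c$-structure of this complex structure or of its conjugate.
\end{lemma}

\begin{proof}
Let $c$ and $p_{+}$ be the equivariant classes $c_1(\s)$ and $p_1(\Lambda^{+})$, and put $\gamma=c^2-p_{+}\in H^4_G(X;\F_p)$. We first show that $\gamma=0$. For an equivariant line bundle $L$, the virtual representation
$$
R_L=I(\s+L)+\overline{I(\s-L)}-J(L)
$$
has dimension $0$. The index theorem \cite{AS} gives
\begin{equation}\label{ch}
\begin{split}
ch(R_L)&=\int_Xe^L\Bigl(2\cosh\frac c2-2\cosh\frac{\sqrt{p_{+}}}2\Bigr)\hat A\\
&=\int_Xe^L\,\frac\gamma4\Bigl(1+\frac{c^2+p_{+}}{48}-\frac{p_1}{24}+\cdots\Bigr).
\end{split}
\end{equation}
This is valid in $\F_p[u]/(u^3)$, as one sees by expanding the fixed point formula in $\Z[\zeta_p]/(p)=\F_p[u]/(u^{p-1})$, with $\zeta_p=e^u$.

Apply Theorem 2.1 with $W_1=\s-L$, $W_2=\s$, $\Lambda=L$, $\theta=1$, $j=0$ and $m=1$. The splittings correspond to the pairs $(\s+A,\s-A)$, and $n(\s+A)+n(\s-A)=A^2$. Suppose $A\neq0$ and both invariants are nonzero. Then $A^2\leq0$ by Lemma 3.1, and $A^2\neq 0$ because $\s$ is a vertex. If $A^2=-1$, one of the two classes lies in $\B$, contradicting Lemma 3.2. So $A^2\leq-2$, and the product of the two invariants is divisible by $u^2$ for degree reasons. Only $A=0$ remains, and it contributes $\pm SW_X(c)^2(1-c_1(R_L)/t)$. Hence $c_1(R_L)=0$, that is, $\int_XL\gamma=0$ for every $L$.

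The ring $H_G^{even}(X;\F_p)$ is free over $\F_p[u]$, on lifts of a basis of $H^\ast(X)$. Since $\int_X\gamma=0$ and the intersection form is unimodular, it follows that $\gamma=\gamma_0u^2$ with $\gamma_0\in\F_p$. Now $R_0=0$ by Lemma 3.1, while the $u^2$ term of \eqref{ch} for $L=0$ is $\gamma_0\chi u^2/48$. Hence $\gamma=0$.

Near $F$ we have $p_{+}=c_1(TX)^2$. So, after conjugating the complex structure if necessary, $c=c_1(TX)$ in $H^2_G(F;\F_p)$. This proves the lemma when $F$ is a point. When $F$ is a sphere, the weights agree and $c\cdot F\equiv2+F^2\pmod p$. It remains to show that this congruence is an equality.

The congruence shows that $[F]\neq0$. By Fintushel-Stern \cite{FS}, an essential embedded sphere in $X$ has $F^2<0$, and either $F^2+|c\cdot F|\leq-2$ or one of $c\pm2F$ is a basic class. Lemma 3.2 excludes the second alternative. Next, average the $G$-signature formula
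$$
\sigma=\sum_{\text{spheres}}F^2\csc^2\frac{\pi a}{p}-\sum_{\text{points}}\cot\frac{\pi a}p\cot\frac{\pi b}p
$$
over the generators of $G$, where $a,b$ are the rotation numbers. The average of $\csc^2$ is $(p+1)/3$, and by the Cauchy-Schwarz inequality each point contributes at most $(p-2)/3$ in absolute value. As $|\sigma|\leq\chi$, we get $\sum|F^2|\leq\chi$. Hence $|c\cdot F-2-F^2|\leq2\chi<p$.
\end{proof}

Fix a vertex $\s$, and use the complex structures for which it is canonical. Let $K$ be the dual of its determinant line bundle, and abbreviate $I(\s+L)$ to $I(L)$. Comparing dimensions and fixed point contributions gives
\begin{equation}\label{JI}
J(L)=I(L)+I(K+L),\qquad I(K)=\overline{I(0)} .
\end{equation}
Let $a_F,b_F\in\F_p$ be the weights on the cotangent space at a point of $F$, with $b_F=0$ if $F$ is a sphere. Then $K$ has weight $\kappa_F=a_F+b_F$.

We call an equivariant line bundle $D$ {\it simple} if it satisfies the following conditions:
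\begin{itemize}
\item[(i)] $\s+D$ is $G$-basic, $n(\s+D)=0$, and $D$ is not divisible by $p$ in $H^2(X)$;
\item[(ii)] if $D=D_1+D_2$ equivariantly, where both $\s+D_f$ are $G$-basic and both $D_f$ are nonzero in $H^2(X)$, then $D_1\cdot D_2\geq2$.
\end{itemize}
This imitates the definition of a $2$-connected divisor. In the next lemma $H$ corresponds to the space of sections of its dualizing sheaf, and the last assertion corresponds to the absence of base points.

\begin{lemma}
Let $D$ be simple, with weight $d_F$ on $F$. Then
$$
H=I(K+D)-I(K)+1
$$
is an actual representation of $G$, of dimension $D^2+1$. For each $F$, either $d_F\in\{0,-a_F,-b_F\}$, or $\kappa_F+d_F$ is a weight of $H$.
\end{lemma}

\begin{proof}
The dimension follows from $K\cdot D=D^2$. Set $u=1$, and take $\theta=x^\nu(1-x^{p-1})^N$, where $\nu$ is the number attached to $\s+D$ after (c) and $N$ is large. Then $\varphi_{\s+D}(\theta f)$ is a nonzero multiple of $f(0)$.

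Consider a splitting $D=D_1+D_2$ with both $\varphi_{\s+D_f}$ nonzero. By \eqref{add} and Lemma 3.1, $D_1\cdot D_2\geq0$. If $D_1\cdot D_2\leq1$ and both classes are nonzero, then by (ii) the support of $\varphi_{\s+D_1}\otimes\varphi_{\s+D_2}$ misses $x_1+x_2=0$. So $\theta(x_1+x_2)$ annihilates this product.

Theorem 2.1 thus applies with $W_1=W_2=\s$ and $\Lambda=D$, and only $(D,0)$ and $(0,D)$ contribute. By \eqref{JI}, their terms for $j=0$ are nonzero multiples of $e(H-1;t)$ and $e(H-1;-t)$. For $j=1$ they are multiplied by the two values of $s_1$. These values differ by $t$ times $\dim I(W_3+D)-\dim I(W_3)$, which is nonzero mod $p$ for a suitable $W_3$ because $p\nmid D$. Eliminating the second term, we see that $t\,e(H-1;t)=e(H;t)$ is a polynomial. So $H$ is an actual representation.

Now suppose $d_F\notin\{0,-a_F,-b_F\}$. Blow up a point of $F$, with exceptional curve $\E$. Let $\s'$ be the extension of $\s$ which is canonical near $\E$. Then $K'=K+\E$, and \eqref{JI} holds on the blow-up. Let $L$ have weight $l$ at the point. For $k\geq0$,
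\begin{equation}\label{jets}
I(\s+L)-I(\s'+L-k\E)=\sum_{\alpha,\beta\geq0,\ \alpha+\beta<k}q^{\,l+\alpha a_F+\beta b_F}.
\end{equation}
So by (c) and Lemma 3.1, $\varphi_{\s'-k\E}=0$ for all $k>0$. On the other hand, $\varphi_{\s'+D-2\E}(\theta f)$ is still a nonzero multiple of $f(0)$, because $d_F(d_F+a_F)(d_F+b_F)\neq0$.

On the blow-up, take $W_1=W_2=\s'$ and $\Lambda=D-2\E$. Consider a splitting $L_f=D_f+k_f\E$ with $L_1\cdot L_2\leq 0$ and $\langle\;\cdot\;\rangle_{\mathbf L}\neq0$. Since $k_1+k_2=-2$, we have $D_1\cdot D_2\leq k_1k_2\leq1$. By (c) and the choice of $\theta$, one of the $D_f$ is zero, say $D_2$. Then $k_2\geq0$ and $k_1k_2\geq0$, which forces $k_2=0$. So again Theorem 2.1 applies, and only $(\Lambda,0)$ and $(0,\Lambda)$ contribute. The argument above shows that
$$
I(\s'+K'+\Lambda)-I(\s'+K')+1
$$
is an actual representation. Since $K'+\Lambda=K+D-\E$, it equals $H-q^{\kappa_F+d_F}$ by \eqref{jets}.
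\end{proof}

\section{Actions of large prime order}

\noindent{\bf Proof of Theorem 1.1}

\vspace{1mm}

Suppose $G=\Z_p$ acts nontrivially, with $p\nmid\delta(X)$ and $p>(12\chi\ell)^{7\chi\ell}$. Since $p>b_2+1$, the action is trivial on cohomology, and Section 3 applies. We distinguish three cases:
\begin{itemize}
\item[(1)] $\B=\{0\}$;
\item[(2)] $\B\neq\{0\}$, and $(c-c')^2>0$ for all distinct $c,c'\in\B$;
\item[(3)] $(c-c')^2=0$ for some distinct $c,c'\in\B$.
\end{itemize}

We first find simple line bundles in Cases 2 and 3. Let $\s$ be a vertex, and suppose $D$ satisfies (i) but violates (ii). By \eqref{add},
$$
-n(\s+D_1)-n(\s+D_2)=D_1\cdot D_2\leq 1,
$$
so we may assume that $n(\s+D_1)=0$. Then $2D_1$ and $2D_2=2D-2D_1$ are nonzero differences of elements of $\B$, and
\begin{equation}\label{split}
D^2=D_1^2+D_2^2+2D_1\cdot D_2
\end{equation}
is a sum of three nonnegative terms.

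In Case 2, each $c\in\B$ is the unique maximum on $\B$ of the pairing with $c$, so it is a vertex of the convex hull. Choose distinct vertices $\s$ and $\s+V$ with $V^2$ minimal. Comparing with the pair $\pm c$ gives $0<V^2\leq2\chi+3\sigma<5\chi$, so $p\nmid V$. By \eqref{split} and the minimality of $V^2$, the bundle $D=V$ is simple.

In Case 3, write $c$ and $c'$ as convex combinations of vertices. By Lemma 3.2, two distinct vertices $c_1,c_2$ satisfy $c_1\cdot c_2=2\chi+3\sigma$. The face on which the pairing with $c_1$ is maximal then contains an edge at $c_1$. Let $\s$ and $\s+V$ be the ends of this edge. Then $V^2=K\cdot V=0$, and the divisibility of $V$ is at most $\ell$, by Lemma 3.1. Let $\mathcal D$ be the set of equivariant line bundles $D$ such that $\s+D$ is $G$-basic and $D=\lambda V$ in $H^2(X)$ with $0<\lambda\leq1$. They all satisfy (i). If $D\in\mathcal D$ violates (ii), then $D_1\cdot D_2=0$ by \eqref{split}. The classes of $\s+D_1$ and $\s+D_2$ then lie in $\B$ and have their midpoint on the edge, so $D_1,D_2\in\mathcal D$. By induction on $\lambda$, the bundle $V$ is therefore an equivariant sum of at most $\ell$ simple elements of $\mathcal D$. We fix such a decomposition.

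In both cases, Lemma 3.3 shows that $V|_F$ is either trivial or isomorphic to $K|_F$. So its weight $v_F$ is $0$ or $\kappa_F$. In Case 3, each summand $D$ has $H=q^h$ for some $h$, and
\begin{equation}\label{lin}
d_F=j+\lambda v_F
\end{equation}
for some $j$ independent of $F$.

Recall the fixed point formula \cite{AS}. At a primitive $p$-th root of unity $q$ we have $I(L)=\sum_FI_F(L)$. If $L$ has weight $l$ on $F$, and we drop the subscript $F$, then
$$
I_F(L)=\frac{q^l}{(1-q^a)(1-q^b)}\qquad\text{or}\qquad
I_F(L)=q^l\left(\frac{L\cdot F+1}{1-q^a}-\frac{F^2\,q^a}{(1-q^a)^2}\right),
$$
according as $F$ is a point or a sphere. Lemmas 3.1 and 3.4 give
\begin{gather}
\sum_F\bigl(I_F(0)+I_F(K)\bigr)=2\chi_h,\label{one}\\
\sum_F\rho_F=H-1,\qquad\text{where }\rho_F=I_F(K+D)-I_F(K).\label{two}
\end{gather}

We now replace all weights by integers. Consider the residues $a_F,b_F$, and for each of the chosen simple bundles the weights of $H$; in Case 3 include also the $d_F$ and $j$. There are at most $7\chi\ell$ of them. By the pigeonhole principle, after a change of generator of $G$ they are all represented by integers of absolute value less than $p/(12\chi\ell)$. We use these integers, and put $\kappa_F=a_F+b_F$ and $v_F\in\{0,\kappa_F\}$ accordingly; in Case 2 we put $d_F=v_F$.

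The congruences in Lemma 3.4, the relation \eqref{lin} with its denominator cleared, and the relation expressing $v_F$ as the sum of the weights of the summands, all become equalities of integers. After clearing denominators, \eqref{one} and \eqref{two} state that certain integral Laurent polynomials vanish at a primitive $p$-th root of unity. Their exponents have absolute value at most $(2\chi+3)p/(12\chi\ell)<p/4$, so they vanish identically. Hence \eqref{one} and \eqref{two} are identities between rational functions of a variable $q$. We remain free to change the signs of all weights at once.

Call $F$ a {\it source} if its nonzero cotangent weights are positive, a {\it sink} if they are negative, and a {\it saddle} otherwise. Every sphere is a source or a sink. As $q\rightarrow\infty$, the function $I_F(0)$ tends to $1$ for a sink and to $0$ otherwise. As $q\rightarrow0$, it tends to $1$ for a source and to $0$ otherwise. Also $I_F(K)(q)=I_F(0)(1/q)$. So \eqref{one} gives
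\begin{equation}\label{count}
\#\{\text{sources}\}+\#\{\text{sinks}\}=1+b_2^{+}>2 .
\end{equation}

Given one of the simple bundles $D$, call $F$ {\it ordinary} if $d_F\in\{0,-a_F,-b_F\}$, and {\it singular} otherwise. The formulas show that $\rho_F$ is bounded at $0$ and at $\infty$ when $F$ is ordinary. We shall use the following observation twice.

\vspace{1mm}

$(\ast)$ {\it It is impossible that every $F$ is ordinary and $D$ is equivariantly trivial on every fixed sphere.}

\vspace{1mm}

Indeed, $H-1$ would be a bounded Laurent polynomial, hence equal to the constant $D^2\geq0$. Each $\rho_F$ would vanish, except at the points with $d_F\neq0$. At such a point, say with $d_F=-a$, we have $\rho_F=q^b/(1-q^b)$, so that $\rho_F(q)+\rho_F(1/q)=-1$. Hence there are no such points, and $D$ is trivial on the whole fixed set. But $H_G^\ast(X;\F_p)$ has no $u$-torsion, so by the localization theorem it injects into the equivariant cohomology of the fixed set. Thus $p$ divides $D$, contrary to (i).

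\vspace{1mm}

{\bf Case 1}. The class $0$ has a unique $G$-basic lift $\s$, which must equal its conjugate $\s+K$. So $\kappa_F=0$ for all $F$. Then every $F$ is a saddle, contradicting \eqref{count}.

\vspace{1mm}

{\bf Case 2}. A singular $F$ has $d_F=\kappa_F\neq0$, and $2\kappa_F$ is a weight of $H$. Suppose there is one. After changing signs, we may assume that the largest value $\kappa$ of $\kappa_F$ over singular $F$ is positive. The function $q^{-d_F}I_F(K+D)$ is bounded as $q\rightarrow\infty$, so the left side of \eqref{two} is $O(q^\kappa)$. The right side has degree at least $2\kappa$, since $H$ has no negative coefficients. This is absurd, so every $F$ is ordinary. On a sphere $\kappa_F=a_F\notin\{0,-a_F\}$, so $V$ must be trivial there. This contradicts $(\ast)$.

\vspace{1mm}

{\bf Case 3}. Let $D$ be one of the simple summands of $V$. We first show that
\begin{equation}\label{eff}
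d_F\leq0\text{ at every source},\qquad d_F\geq0\text{ at every sink}.
\end{equation}
This is clear for ordinary $F$. A singular $F$ has $\kappa_F+d_F=h$, which gives \eqref{eff} if $h=0$. Moreover, by \eqref{lin}, $h-j$ equals $\kappa_F$ or $(1+\lambda)\kappa_F$. So $\kappa_F$ has the sign of $h-j$ for every singular $F$.

Suppose $h>0$. As $q\rightarrow\infty$ we have $\rho_F=o(q^h)$ unless $F$ is a singular sink. By \eqref{two} a singular sink exists. Hence $j>h$, and every singular $F$ has $\kappa_F<0$. So no source is singular, and a singular sink has $d_F=h-\kappa_F>0$. This proves \eqref{eff}. The case $h<0$ is symmetric, and gives $j<h$.

Summing \eqref{eff} over the summands, we get $v_F\leq0$ at sources and $v_F\geq0$ at sinks. But $\kappa_F$ is positive at sources and negative at sinks. So $V|_F$ is trivial at every source and every sink. For each summand $D$ it follows that $d_F=j$ at all of them, and that $D\cdot F=0$ for every sphere.

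Fix one summand $D$, and suppose $j\neq0$. After changing signs, $j>0$. Then $h\geq0$ by the above, and there are no sources by \eqref{eff}. Let $q\rightarrow0$ in \eqref{two}. At a sink, $\rho_F=(q^j-1)I_F(K)$ tends to $-1$. At an ordinary saddle, $\rho_F$ tends to $0$ or $-1$. At a singular saddle, $\rho_F=q^hI_F(0)-I_F(K)$ tends to $0$. By \eqref{count}, the limit of the left side is less than $-2$. The limit of the right side $q^h-1$ is at least $-1$, a contradiction.

Hence $j=0$, and therefore $h=0$. A singular $F$ would then have $\kappa_F=0$ and $d_F=0$, which is absurd. So every $F$ is ordinary, and $D$ is trivial on every sphere. This contradicts $(\ast)$, and Theorem 1.1 is proved.

\vspace{2mm}

\noindent{\bf Proof of Corollary 1.2}

\vspace{1mm}

(1) An even form has no class of square $-1$, so $X$ is SW-minimal. A homotopy $K3$ surface has nonzero Seiberg-Witten invariant by Morgan-Szab\'o \cite{MS}.

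(2) By Taubes \cite{T1,T2}, the canonical class $K_X$ is basic, and every basic class has the form $c'=C-C'$ with $C+C'=K_X$. Here each of $C,C'$ is represented by a disjoint union, possibly empty, of connected symplectic surfaces $C_i$ of genus $1+C_i^2$ with $K_X\cdot C_i=C_i^2$. By minimality none of them is a sphere. So the adjunction inequality gives $|c\cdot C_i|\leq K_X\cdot C_i$ for every basic class $c$. Hence $c\cdot c'\leq K_X^2$, and $X$ is SW-minimal.

(3) The basic classes are $\pm K_X$, with invariants $\pm1$ (cf. \cite{W}), and $K_X^2>0$. So $X$ is SW-minimal, with $\delta(X)=\ell(X)=1$.

\end{document}
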